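\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\si{\sigma}
\def\de{\delta}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\x{{\mathsf x}}
\def\dist{\operatorname{dist}}

\title{Anosov groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

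\begin{abstract}
\noindent
We construct infinite Anosov (equivalently, Morse) subgroups of $SL(D,\R)$ which have Kazhdan's property (T) and are not commensurable to lattices in semisimple Lie groups. They can be chosen to have virtual cohomological dimension two, or to contain any given cubulated hyperbolic group as a quasiconvex subgroup. Unlike the Kazhdan lattices, they are not rigid: each has a curve of pairwise nonconjugate faithful Anosov representations. The main tool is a combination theorem for two-dimensional complexes of groups, which produces Anosov representations of groups having no splittings.
\end{abstract}

\tableofcontents

\section{Introduction}

Anosov subgroups were introduced by Labourie \cite{La} and Guichard--Wienhard \cite{GW}. Kapovich, Leeb and Porti \cite{KLP1} identified them with the groups whose actions on symmetric spaces are {\em Morse}, and proposed them as a tractable but broad class of infinite covolume groups in higher rank. This paper concerns the breadth of that class: which groups are Anosov?

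The known examples, surveyed in \cite{Ca}, come from a few sources. There are the convex cocompact groups in rank one. There are the {\em cubulated} hyperbolic groups, i.e.\ those acting properly and cocompactly on CAT(0) cube complexes; these are Anosov by Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ}, extending the case of Coxeter groups \cite{DGKLM}. Finally, there are free products and amalgams, see \cite{DK,DeT,DT}. Property (T) excludes both cubulations and splittings. As far as we know, the only infinite Kazhdan groups previously known to be Anosov were, up to commensurability, the uniform lattices in $Sp(n,1)$, $n\ge2$, and $F_4^{-20}$. The same holds with ``Anosov'' weakened to ``hyperbolic and linear in characteristic zero''.

Hyperbolic Kazhdan groups themselves are abundant, see \cite{Zu,OW,CCKW}. However, the usual spectral criterion for property (T) also forces fixed points in symmetric spaces \cite{Wa,IN}, and superrigidity \cite{Co} obstructs the linearity of quotients of the above lattices, see \cite{CST}. One might therefore suspect that Anosov Kazhdan groups are always lattices. Our main result shows that they are not.

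\begin{thm}[Anosov Kazhdan groups]\label{thm:main}
Let $\La$ be a cubulated hyperbolic group, possibly trivial. There exists an infinite word hyperbolic group $\Ga$ such that:

1. $\Ga$ has property (T).

2. For some $D$, there is a family of pairwise nonconjugate faithful Anosov representations $\rho_T:\Ga\to SL(D,\R)$, $T\ge T_0$, depending polynomially on $T$.

3. $\La$ is a quasiconvex subgroup of $\Ga$.

4. If $\La$ is trivial, then $\Ga$ has virtual cohomological dimension two.
\end{thm}

Here and below, the Anosov condition refers to flags consisting of a line and a hyperplane. The uniform lattices in $Sp(n,1)$, $n\geq 2$, and $F_4^{-20}$ have virtual cohomological dimension at least eight. Hence:

\begin{cor}[Linear hyperbolic Kazhdan groups]
There is an infinite hyperbolic Kazhdan group which is a discrete undistorted subgroup of $SL(D,\R)$ and is not commensurable to a lattice in any semisimple Lie group.
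\end{cor}

The dimension $D$ is very large. We do not know whether similar examples exist in rank one.

\medskip
We now describe the construction. The group $\Ga$ is generated by many copies of one virtually cubulated group $H$, which contains $F=(\Z/2)^m$. Property (T) results from two competing estimates for actions on Hilbert spaces. Inside $H$, the whole group $F$ displaces a point by at most a constant times the average displacement of the generators, with a constant independent of $m$. On the other hand, the copies of $F$ are made to commute along an expander. At a point which is close to being harmonic, this forces $F$ to displace much more than its generators do.

The first estimate comes from a nonunitary linear representation of $H$ in which the generators have small rank and their roots satisfy few linear relations. This leaves room for a family of generalized Cartan matrices for $\Ga$, depending on a large parameter $T$. A positivity argument then shows that the associated representations are Anosov.

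Several ingredients have well-known models. The Cartan matrices generalize those of Tits and Vinberg \cite{Vi}, and the use of invariant cones is in the spirit of \cite{BPS}. The first estimate follows the bounded generation method of Shalom and Kassabov \cite{Sh1,Ka}. It is transferred to $H$ by a limiting argument as in \cite{Sh2} and by small cancellation, compare \cite{OW}. The second estimate is modelled on expander codes \cite{SS}.

\medskip
{\bf Organization of the paper.}
Section \ref{sec:prelim} collects background. In section \ref{sec:comb} we prove the combination theorem, and in section \ref{sec:sheaf} a deformation lemma which supplies its input. The group $H$ is constructed in section \ref{sec:H}. In section \ref{sec:T} we define $\Ga$ and prove property (T). In section \ref{sec:rep} we construct the representations and prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

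All modules are real and finite-dimensional. We write $|\ga|$ for word length and $\si_1\ge\si_2\ge\dots$ for singular values.

\subsection{Anosov representations}

We use the following characterization \cite{KLP2,BPS}: a representation $\rho$ of a finitely generated group $\Ga$ satisfies
\begin{equation}\label{eq:gap}
\frac{\si_2(\rho(\ga))}{\si_1(\rho(\ga))}\le Ce^{-c|\ga|}\qquad(\ga\in\Ga)
\end{equation}
for some $C,c>0$ if and only if $\Ga$ is hyperbolic and $\rho$ is Anosov.

\begin{thm}[\cite{Ag}, \cite{DFWZ}, {\cite[Lemma 2.1]{DT}}]\label{thm:cub}
A hyperbolic group with a cubulated subgroup of finite index is residually finite and admits an Anosov representation.
\end{thm}

\subsection{Displacement in Hilbert spaces}

Given an affine isometric action on a Hilbert space with base point $\xi$, we put $\de(g)=|g\xi-\xi|$, and $\de(Y)=\sup_{g\in Y}\de(g)$ for a subset $Y$. A subgroup $Y$ with $\de(Y)<\infty$ fixes a point within distance $\de(Y)$ of $\xi$.

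If $G$ has a finite generating set $G_0$ and the pair $(G,Y)$ has relative property (T), then
\begin{equation}\label{eq:relT}
\de(Y)\le C\,\de(G_0)
\end{equation}
for all actions and base points. Indeed, $Y$ has bounded orbits in every action \cite{BHV}, and the constant is uniform because one can take $\ell^2$-sums of actions. We will apply this to $Y=G$ commensurable with $SL(3,\Z)$, and to
\begin{equation}\label{eq:shalom}
G=EL_3(\Z[t])\ltimes\Z[t]^3,\qquad Y=\Z[t]^3 .
\end{equation}
Relative property (T) for the latter pair follows from the corresponding statement for $EL_2$, proved by Shalom \cite[Theorem 3.4]{Sh1}.

\begin{lem}[Abelian groups]\label{lem:ab}
Let $Y_1,\dots,Y_n$ be subgroups with bounded orbits of an abelian group $Y$. Suppose that every proper subgroup of $Y$ fails to contain at least $h\ge1$ of them. Then $h\,\de(Y)^2\le4\sum_j\de(Y_j)^2$.
\end{lem}
\proof
The group $Y=Y_1\cdots Y_n$ has bounded orbits. Take its fixed point nearest to $\xi$ as the origin. The projections $p_j$ to the $Y_j$-fixed subspaces commute. A joint eigenspace on which fewer than $h$ of them vanish is fixed by $Y$, hence orthogonal to $\xi$. Therefore $h|\xi|^2\le\sum|\xi-p_j\xi|^2\le\sum\de(Y_j)^2$, while $\de(Y)\le2|\xi|$.
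\qed

\section{A combination theorem}\label{sec:comb}

\subsection{Block systems and Cartan matrices}

Let $\cG$ be a finite connected bipartite graph of girth at least $100$, with all valences at least two. Its two kinds of vertices are called {\em blocks}, denoted $R,S$, and {\em nodes}, denoted $x,y,z$. We write $x\in R$ if $x$ is adjacent to $R$.

\begin{dfn}[Block system]
A {\em block system} on $\cG$ consists of finitely generated groups $H_R$, nontrivial finite groups $F_x$, and embeddings $F_x\subset H_R$ for $x\in R$, such that
\begin{equation}\label{eq:triple}
F_z\cap F_xF_y=\{1\}\ \text{ in }H_R\qquad\text{for }x,y,z\in R,\ z\notin\{x,y\}.
\end{equation}
Its {\em direct limit} $\Ga$ is the free product of the $H_R$, with the copies of each $F_x$ identified.
\end{dfn}

A {\em representation} of the system consists of $H_R$-modules $W_R$, of $F_x$-modules $U_x$ without nonzero fixed vectors, and of $F_x$-equivariant embeddings $\iota_x:U_x\to W_R$ for $x\in R$ such that $W_R=\iota_xU_x\oplus W_R^{F_x}$. Let $\pi_x:W_R\to U_x$ be the resulting projection.

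A {\em matrix} is a family of linear maps $A_{SR}:W_R\to W_S$ such that $\pi_xA_{SR}$ does not depend on $S\ni x$ and $A_{SR}\iota_y$ does not depend on $R\ni y$. It is a {\em Cartan matrix} if $A_{RR}=\mathrm{id}$ for all $R$.

Let $E$ be the quotient of $\bigoplus W_R$ in which the copies of each $U_x$ are identified. A matrix induces maps $A_S:E\to W_S$. For a Cartan matrix we have $E=W_R\oplus\ker A_R$, and we let $H_R$ act trivially on the second summand:
\begin{equation}\label{eq:action}
\rho(g)w=w+(g-1)A_Rw\qquad(g\in H_R).
\end{equation}
For $g\in F_x$ the last term is $\iota_x(g-1)\pi_xA_Rw$, which does not depend on $R\ni x$. Thus a Cartan matrix defines a representation $\rho:\Ga\to GL(E)$.

\subsection{Positivity}

A {\em type} at $R$ is either a node of $R$ or the symbol $0$. We put $F_0=\{1\}$. Suppose that for every block $R$ and every type $a$ at $R$ we are given finite sets $\cU^a_R\subset W_R$ and $\cV^a_R\subset W_R^*$ of $F_a$-fixed elements. For $u\in\cU_R^a$, $v\in\cV_R^b$ and $g\in F_bF_a$ we then have $v(u-gu)=0$. We call these sets {\em positive} if there is $c>0$ such that in all other cases
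\begin{equation}\label{eq:pos}
v(u-gu)\ge c\|g\|\qquad(u\in\cU^a_R,\ v\in\cV^b_R,\ g\in H_R-F_bF_a).
\end{equation}
Here $\|g\|$ is the operator norm on $W_R$.

\begin{dfn}[Positive matrix]\label{dfn:posmat}
Let $r\in\{0,2\}$. A matrix $B$ is {\em $r$-positive} if the following holds for all blocks $S,R$, where $d=\dist(S,R)$. If $d\le r$, then $B_{SR}=0$. Otherwise $B_{SR}$ is a finite sum of terms $u\otimes v$ with $u\in\cU_S^a$, $v\in\cV_R^b$, and the set of types $(a,b)$ of these terms
\begin{itemize}
\item equals $\{(x,y)\}$ if $d=r+2$,
\item equals $\{(x,0),(0,y)\}$ if $d=r+4$,
\item contains $(0,0)$ if $d\ge r+6$.
\end{itemize}
In the first two cases, $x\in S$ and $y\in R$ are the nodes on the geodesic from $S$ to $R$.
\end{dfn}

\begin{thm}[Combination]\label{thm:comb}
Consider a representation of a block system in which every $H_R$ acts with determinants $\pm1$ and satisfies \eqref{eq:gap} on the sum of $W_R$ and a trivial line. Let $A$ be a Cartan matrix, and let $B$ be $0$-positive and $B'$ be $2$-positive with respect to the same positive sets. Then there is $K$ such that, for all sufficiently large $T$, the Cartan matrices
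$$A-T(B+KB')$$
define pairwise nonconjugate faithful Anosov representations $\rho_T$ of $\Ga$. In particular, $\Ga$ is hyperbolic.
\end{thm}

The proof occupies the rest of this section. The constants $c,C>0$ depend only on the data in the hypothesis. We choose a large number $L$, then $K\gg L$, and then $T\ge K^2$.

\subsection{Normal forms}

Let $\ell(\ga)$ be the least number of elements of block groups whose product is $\ga$. Given $\ga\ne1$, write
$$\ga=g_l\cdots g_1,\qquad g_i\in H_{R_i},\quad l=\ell(\ga).$$
Put $\epsilon_i=0$ if $g_i\in F_x$ for some $x\in R_i$, and $\epsilon_i=1$ otherwise. We choose the factorization so that $(\epsilon_l,\dots,\epsilon_1)$ is lexicographically minimal. Let $\ga_i=g_i\cdots g_1$. A node $x\in R_i$ is a {\em descent at $i$} if $\ell(f\ga_i)<i$ for some $f\in F_x$. This holds, in particular, if $g_i\in F_x$.

Choose a block $R_0$ at distance $6$ from $R_1$, and put $d_i=\dist(R_{i-1},R_i)\ge2$. If $d_i\le4$, let $x_i\in R_{i-1}$ and $z_i\in R_i$ be the nodes on the geodesic joining these blocks. Call $i$ {\em absorbing} if $d_i=2$, or if $d_i=4$ and $x_i$ is a descent at $i-1$. Define a type at $R_i$ by $a_i=z_i$ if $i$ is absorbing, and $a_i=0$ otherwise.

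\begin{lem}\label{lem:nf}
(i) If $d_i=2$, then $x_i$ is not a descent at $i-1$.

(ii) If $b$ is a type at $R_i$ and $g_i\notin F_b$, then $g_i\notin F_bF_{a_i}$.
\end{lem}
\proof
(i) Otherwise $\ell(\ga_i)<i$, because $x_i\in R_i$.

(ii) We may assume that $i$ is absorbing. Then $\ell(f'\ga_{i-1})\le i-1$ for all $f'\in F_{z_i}$; when $d_i=4$ this holds because $x_i$ and $z_i$ lie in a common block. In particular, $g_i\notin F_{z_i}$. Suppose that $g_i=ff'$ with $f\in F_b$ and $f'\in F_{z_i}$. Then $b$ is a node, and we can replace $g_i$ by $f$ at the cost of changing the factors with smaller indices. Lexicographic minimality gives $g_i\in F_y$ for some $y\in R_i$. By \eqref{eq:triple}, $y=b$, a contradiction.
\qed

\subsection{Growth along perturbed orbits}

Fix, for every block $R$, an element $h_R\ne1$ of $H_R$ and elements $u_R\in\cU_R^0$, $v_R\in\cV_R^0$. We follow the vector $y_0=(1-h_{R_0})u_{R_0}$ along the word, allowing an error $e_i\in E$ at each step:
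$$w_0=y_0+e_0,\qquad w_i=\rho_T(g_i)w_{i-1}+e_i=w_{i-1}+y_i+e_i .$$
Here $y_i\in W_{R_i}$ by \eqref{eq:action}.

For a type $a$ at $R_i$, let $\beta_i^a$ be the sum of the numbers $Tv(y_j)$ over all $j<i$ and all terms $u\otimes v$ of $B_{R_iR_j}$ with $u$ of type $a$, plus $K$ times the same sum for $B'$. For a type $b$ at $R_i$ put
$$\mu_i^b=\|g_i\|\sum_{a:\ g_i\notin F_bF_a}\beta_i^a\quad(i\ge1),\qquad N_i=\mu_0^0+\dots+\mu_i^0,$$
where $\mu_0^b=0$ if $h_{R_0}\in F_b$, and $\mu_0^b=1$ otherwise. We allow all errors with $|e_i|\le N_i/(TK)$.

\begin{prop}[Growth]\label{prop:growth}
There is a constant $C_0$ such that
\begin{equation}\label{eq:mass}
|y_i|\le C_0\mu_i^0,\qquad C_0^{-1}\mu_i^b\le v(y_i)\le C_0\mu_i^b\quad(v\in\cV^b_{R_i})
\end{equation}
for all $i\ge0$. Moreover, for $i\ge1$ all $\beta_i^a$ are nonnegative and
\begin{equation}\label{eq:lead}
\beta_i^{a_i}\ge LN_{i-1}.
\end{equation}
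\end{prop}
\proof
We use induction on $i$; for $i=0$, \eqref{eq:mass} follows from \eqref{eq:pos}. By Lemma \ref{lem:nf}(ii), inequality \eqref{eq:lead} implies
\begin{equation}\label{eq:big}
\mu_i^b\ge L\|g_i\|N_{i-1}\quad\text{whenever }g_i\notin F_b.
\end{equation}
In particular, $N_i\ge2N_{i-1}$ and $\mu_i^0\ge N_i/2$.

{\em Step 1: \eqref{eq:lead} for $i$ implies \eqref{eq:mass} for $i$.}
We have
$$y_i=(1-g_i)\Big(T\sum_{j<i}(B+KB')_{R_iR_j}\,y_j+e\Big),$$
where $e$ collects the contributions of $A$ and of the errors. By induction, $|e|\le CC_0N_{i-1}$. Without $e$, \eqref{eq:mass} would follow from \eqref{eq:pos}, with a constant depending only on the data. We take $C_0$ at least twice that constant. If $g_i\in F_b$, then $v(y_i)=0=\mu_i^b$. Otherwise \eqref{eq:big} shows that the contribution of $e$ is negligible, once $L$ is large.

{\em Step 2: \eqref{eq:lead} holds for $i+1$.}
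Nonnegativity of the $\beta^a_{i+1}$ follows from \eqref{eq:mass}. Put $a=a_{i+1}$ and $\beta=\beta_{i+1}^a$. As $K\gg L$, it suffices to show that
\begin{equation}\label{eq:goal}
\beta\ge cK\mu_i^0 .
\end{equation}
If $d_{i+1}\ge6$, or if $d_{i+1}=4$ and $i+1$ is absorbing, then $B_{R_{i+1}R_i}$ has a term of type $(a,0)$. Hence $\beta\ge cT\mu_i^0$ and we are done.

In the remaining cases, $i\ge1$ and $x=x_{i+1}$ is not a descent at $i$. So $g_i\notin F_x$. Since $B_{R_{i+1}R_i}$ has a term of type $(a,x)$,
\begin{equation}\label{eq:port}
\beta\ge cT\mu_i^x .
\end{equation}
This gives \eqref{eq:goal} whenever $\mu_i^x\ge c\mu_i^0/K$. We distinguish three cases.

(a) {\em $d_i\ge6$.} Then $\beta_i^0\ge cTN_{i-1}$, while every $\beta_i^b$ is at most $CTKN_{i-1}$. Hence $\mu_i^x\ge\|g_i\|\beta_i^0\ge c\mu_i^0/K$.

(b) {\em $d_i\le4$ and $g_i\notin F_xF_{z_i}$.} Then $\mu_i^x\ge\|g_i\|(\beta_i^{z_i}+\beta_i^0)$. The vector $y_{i-1}$ contributes only to these two coefficients, so the other $\beta_i^b$ are at most $CTKN_{i-2}$. Moreover, $\beta_i^{z_i}\ge cTN_{i-2}$ by \eqref{eq:big}. For $d_i=4$ this uses a term of type $(z_i,0)$. For $d_i=2$ it uses a term of type $(z_i,x_i)$, and $g_{i-1}\notin F_{x_i}$ by Lemma \ref{lem:nf}(i). Again $\mu_i^x\ge c\mu_i^0/K$.

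(c) {\em $d_i\le4$ and $g_i\in F_xF_{z_i}$.} Then $\|g_i\|\le C$ and $z_i\ne x$, and $i$ is not absorbing by Lemma \ref{lem:nf}(ii). So $d_i=4$ and $g_{i-1}\notin F_{x_i}$. Put $\mu=\mu_{i-1}^{x_i}$; then $\mu\ge N_{i-2}$ by \eqref{eq:big}. All terms of $B'_{R_iR_{i-1}}$ have type $(z_i,x_i)$, and $B_{R_iR_{i-1}}$ has a term of type $(0,x_i)$. Therefore
$$\mu_i^0\le CT(\mu_{i-1}^0+K\mu),\qquad\mu_i^x\ge cT\mu .$$
Since $z_i\ne x$, we have $\dist(R_{i+1},R_{i-1})=d_{i+1}+4$. Hence $B'_{R_{i+1}R_{i-1}}$ has a term of type $(a,0)$. Adding its contribution to \eqref{eq:port}, we obtain
$$\beta\ge cT(K\mu_{i-1}^0+T\mu)\ge cK\mu_i^0 .$$
This completes the induction.
\qed

\subsection{Contraction}

{\em Proof of Theorem \ref{thm:comb}.}
Consider the linear form $\phi(w)=\sum_Sv_S((1-h_S)B_Sw)$ on $E$. For $w=y_j$ all summands are nonnegative, and a block $S$ at distance $6$ from $R_j$ contributes at least $c\mu_j^0$. Thus $\phi(w)$, $|w|$ and $N_i$ are comparable, both for $w=w_i$ and for $w=w_i-e_i$.

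Let $\Omega_i$ be the convex cone generated by the vectors $w_i$, for all allowed choices of errors. We suppress $\rho_T$ from the notation. By linearity and \eqref{eq:big}:
\begin{itemize}
\item $\phi(w)\ge c|w|$ on $\Omega_i$;
\item for $w\in\Omega_{i-1}$ we have $\phi(g_iw)\ge cL\|g_i\|\phi(w)$, and $\Omega_i$ contains the ball of radius $c\phi(g_iw)/(TK)$ around $g_iw$.
\end{itemize}
For large $L$ it follows that $\phi(\ga y_0)>\phi(y_0)$. So $\rho_T$ is faithful.

From now on constants may depend on $T$, but not on $\ga$. For $w,w'\in\Omega_{i-1}$,
$$\frac{|g_iw\wedge g_iw'|}{|g_iw|\,|g_iw'|}\le C\,\frac{\si_2(g_i)}{\si_1(g_i)}\le Ce^{-c|g_i|},$$
where $|g_i|\ge1$ is the word length in $H_{R_i}$. In the slice $\{\phi=1\}$, the set $\Omega_i$ is uniformly bounded and $g_i\Omega_{i-1}$ stays uniformly away from its boundary. Hence $g_i\Omega_{i-1}$ has diameter $D_i\le Ce^{-c|g_i|}$ in the Hilbert metric of $\Omega_i$. By Birkhoff's theorem \cite{Bi}, $g_i$ contracts Hilbert distances by the factor $\tanh(D_i/4)$, which is at most $e^{-c|g_i|}$ for a smaller $c$.

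Consequently $\ga\Omega_0$ has angular diameter at most $Ce^{-c\sum|g_i|}\le Ce^{-c|\ga|}$. Since $\Omega_0$ contains a ball of fixed radius around $y_0$, we get
$$\si_1(\ga)\si_2(\ga)=\|\ga\wedge\ga\|\le Ce^{-c|\ga|}\si_1(\ga)^2 .$$
This is \eqref{eq:gap}.

Finally, let $\dist(S,R)\ge6$. The trace of $\rho_T(h_Sh_R)$ is a quadratic polynomial in $T$. Its leading coefficient is the trace of $(1-h_S)(B+KB')_{SR}(1-h_R)(B+KB')_{RS}$, which is positive by \eqref{eq:pos}. So the $\rho_T$ are pairwise nonconjugate for large $T$.
\qed

\section{Deforming matrices}\label{sec:sheaf}

A {\em sheaf} $\cX$ on $\cG$ consists of finite-dimensional vector spaces at the vertices, called stalks, and linear maps $\cX_R\to\cX_x$ for $x\in R$. A {\em section} is a compatible choice of one vector in each stalk; sections form a space $H^0(\cX)$. A representation of a block system gives two sheaves, $\cW$ with the maps $\pi_x$ and $\cW^*$ with the maps $\iota_x^*$. Its matrices are the elements of $H^0(\cW)\otimes H^0(\cW^*)$.

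For any two sheaves we likewise call the elements of $H^0(\cX)\otimes H^0(\cY)$ {\em matrices}. An {\em $r$-matrix} is a family of tensors $B_{SR}\in\cX_S\otimes\cY_R$, given only for $\dist(S,R)\le r$, any two of which have the same image in every space $\cX_\alpha\otimes\cY_\beta$ to which both map. Here $\alpha,\beta$ are vertices. For $r=\infty$ one recovers the matrices.

We call a sheaf {\em local} if all its maps are surjective and it is a direct sum of sheaves, each supported in a subtree of diameter at most $12$.

\begin{lem}[Deformation]\label{lem:def}
Let $\cX(\la),\cY(\la)$ be sheaves with fixed stalks whose maps depend continuously on $\la\in\R$, and which are local for $\la=0$. Let $r\in\{0,2\}$.

(i) For small $\la$, every $r$-matrix extends to a matrix.

(ii) Every matrix $B(0)$ at $\la=0$ which vanishes on the pairs of blocks at distance $\le r$ is the limit, as $\la\to0$, of matrices $B(\la)$ with the same property.
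\end{lem}
\proof
Sections form the kernel of the coboundary map, which assigns to a family of vectors its defects along the edges. At $\la=0$ this map is onto: for a summand supported in a tree, one solves the equations outwards from a root. Hence the spaces of sections, and of matrices, vary continuously near $\la=0$.

Next we prove (i) for $\la=0$. It suffices to treat one summand of $\cX$ and one of $\cY$, with supports at distance $\le r$. By the girth assumption we may then work in a tree. We define $B_{SR}$ by induction on $d=\dist(S,R)>r$. Let $x\in S$ and $y\in R$ be the nodes on the geodesic. The images of $B_{SR}$ in $\cX_x\otimes\cY_R$ and in $\cX_S\otimes\cY_y$ are prescribed by pairs at distance $d-2$, and they agree in $\cX_x\otimes\cY_y$. By surjectivity, a tensor with these images exists. Every compatibility condition between $(S,R)$ and another pair at distance $\le d$ factors through one of these two images. This completes the induction.

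The dimension of the space of $r$-matrices is upper semicontinuous in $\la$. The rank of the restriction map from matrices to $r$-matrices is lower semicontinuous. The two numbers agree at $\la=0$, so they agree and are constant nearby. This gives (i). It also shows that the kernel of the restriction map varies continuously, which is (ii).
\qed

\section{The main block group}\label{sec:H}

Let $k\ge1$ and $m=15200k$. In this section and the next, $C$ denotes absolute constants; in particular, they do not depend on $k$.

\subsection{Generators and a linear representation}

Let $M=\R^m$ have the basis $e_i$. Put
$$\eta_j=\sum_i\frac{e_i}{i+j},\qquad\eta_j^*=\sum_i\frac{e_i^*}{i+j}\qquad(1\le j\le k),\qquad\eta_0=0,\quad\eta_0^*=0.$$
All minors of the Cauchy matrix $(1/(i+j))$ are nonzero. Let $\tau$ be the inverse of an even integer such that they are units in $\cO=\Z[\tau]$. Then any $m$ of the vectors $e_1,\dots,e_m,\eta_1,\dots,\eta_k$ generate $\cO^m$.

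Let $X=\R^3$ have the basis $\x_1,\x_2,\x_3$, and let $V'=M\oplus X\oplus\R p\oplus\R p'$. Put $\alpha=2p^*+\x_1^*$ and $\alpha'=2p'^*$. We consider the following reflections $1-(\text{root})\otimes(\text{coroot})$ of $V'$:
$$
\begin{array}{l|l|l}
\text{reflection}&\text{root}&\text{coroot}\\ \hline
s_i,\ 1\le i\le m& e_i&2e_i^*\\
t_j,\ 0\le j\le k& p+\eta_j&\alpha\\
t_j',\ 0\le j\le k& p'+\x_1&\alpha'+\eta_j^*\\
15\text{ reflections of }X&\x_i&2\x_i^*+c\,\x_j^*\quad(i\ne j,\ c\in\{0,1,\tau\})
\end{array}
$$
Let $F=\langle s_1,\dots,s_m\rangle\cong(\Z/2)^m$. Let $\Phi$ be the free product of $F$ and of one group of order two for each of the other reflections.

We need three further groups generated by involutions. The nine reflections of $X$ with $c\in\{0,1\}$ generate $GL(3,\Z)$. Reduce them modulo a large prime $q$, to be chosen, and multiply each by its own generator of $(\Z/2)^9$. Let $Q_1,Q_2$ be two copies of the resulting subgroup of $GL(3,\Z/q)\times(\Z/2)^9$. It contains $SL(3,\Z/q)$, and it is a quotient of a Kazhdan group which does not depend on $q$.

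The third group, $\hat\La$, is obtained from $\La*\Z/2*\Z/2*\Z/2$ by equating the generators of $\La$ to long words in the commutator subgroup of $\Z/2*\Z/2*\Z/2$, subject to the $C'(1/6)$ condition over the free product. For trivial $\La$ there are no relations. The group $\hat\La$ is hyperbolic relative to the factors \cite{Os}, so it is hyperbolic and contains $\La$ as a quasiconvex subgroup. It is cubulated by \cite{MS}. It is generated by three involutions and has abelianization $(\Z/2)^3$.

We call the $s_i$ {\em atoms}, and the $t_j,t_j'$ with $j\ge1$ {\em checks}. The remaining $2+15+18+3=38$ generators are called {\em special}. Let
$$V=V'\oplus\bigoplus_t\R\varepsilon_t,$$
where $t$ runs through the generators which are not atoms. Each such $t$ acts by $-1$ on $\varepsilon_t$, and all other generators fix $\varepsilon_t$. The groups $Q_1,Q_2,\hat\La$ act trivially on $V'$. This makes $V$ a module over $\Phi*Q_1*Q_2*\hat\La$.

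For an action on a Hilbert space with a base point we define the {\em energy}
$$\cE=\frac1k\sum_{\text{atoms and checks }a}\de(a)^2+\sum_{\text{special }a}\de(a)^2 .$$
For actions of $\Phi$, only the generators of $\Phi$ are counted. Let $\cN$ be the kernel of $\Phi\to GL(V)$.

\begin{lem}\label{lem:lin}
For every action of $\Phi/\cN$ we have $\de(F)^2\le C\cE$.
\end{lem}
\proof
Commutators act trivially on the $\varepsilon_t$, so they can be computed in $GL(V')$. A product of two reflections of $X$ with the same root is an elementary matrix. Taking commutators, we see that the elementary matrices of $X$ with entry $1$ or $\tau$ are words of bounded length in the special generators. On $V'$,
$$t_jt_0=1+\eta_j\otimes\alpha,\qquad t_0't_j'=1+(p'+\x_1)\otimes\eta_j^* .$$
The commutators of $1+\x_1\otimes\x_2^*$ and $1+\x_2\otimes\x_1^*$ with these are, respectively, $1-\eta_j\otimes\x_2^*$ and $1+\x_2\otimes\eta_j^*$.

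For $\eta\in\cO^m$ let $Y_\eta=\{1+\eta\otimes\zeta:\zeta\in\sum\cO\x_i^*\}$. By \eqref{eq:relT} for the pair \eqref{eq:shalom},
$$\de(Y_{\eta_j})^2\le C(\de(t_j)^2+\cE).$$
The vector $\eta_j-s_i\eta_j$ is a unit multiple of $e_i$, so $Y_{e_i}\subset Y_{\eta_j}\,s_iY_{\eta_j}s_i$. Choosing $j\ge1$ with $\de(t_j)^2\le\cE$, we get $\de(Y_{e_i})^2\le C(\de(s_i)^2+\cE)$. Any $m$ of these $m+k$ groups generate the same abelian group. Lemma \ref{lem:ab} with $h=k$ therefore gives $\de(Y_\eta)^2\le C\cE$ for all $\eta\in\cO^m$. The same argument applies to the transposed matrices. Taking commutators once more,
$$\de(1+\eta\otimes\zeta)^2\le C\cE\qquad\text{for all integral }\eta\in M,\ \zeta\in M^*\text{ with }\zeta(\eta)=0.$$

Let $I,J\subset\{1,\dots,m\}$ be disjoint. A proper subgroup of $\Z^I$ misses at least half of $\{0,1\}^I$. Apply Lemma \ref{lem:ab} to the subgroups $1+\eta\otimes(\Z^J)^*$, $\eta\in\{0,1\}^I$. It shows that the whole group $1+\operatorname{Hom}(\Z^J,\Z^I)$ satisfies $\de^2\le C\cE$. If $|I|=|J|$, then $\prod_{i\in I\cup J}s_i$ is a product of six such block elementary matrices, just as $-1$ is in $SL(2,\Z)$. This bounds the products of an even number of atoms. For the others, multiply by an atom with $\de(s_i)^2\le\cE$.
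\qed

\begin{lem}\label{lem:finite}
There is a finite set $\cN_0\subset\cN-\{1\}$, depending on $k$, such that $\de(F)^2\le C(\cE+\de(\cN_0)^2)$ for every action of $\Phi$.
\end{lem}
\proof
Suppose that a constant $C_1\ge1$ fails for every finite set. Take counterexamples along an exhaustion of $\cN$, rescaled so that $\de(F)=1$. The displacements of the generators stay bounded, so an ultralimit exists. It is an action with $\de(F)=1$ and $\cE+\de(\cN)^2\le1/C_1$. The fixed set of $\cN$ is a $\Phi$-invariant affine subspace, at distance at most $C_1^{-1/2}$ from the base point. Lemma \ref{lem:lin} applies at its nearest point. The sum of the weights in $\cE$ is an absolute constant, so we obtain $1\le C/C_1$. This is false for large $C_1$.
\qed

\subsection{A small cancellation quotient}

For each $\nu\in\cN_0$ choose a relator
$$r_\nu=\nu^{-1}q_1q_1'q_2q_2'q_3q_3'q_4q_4'\in\Pi=\Phi*Q_1*Q_2,$$
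where the $q_i\in Q_1$ and $q_i'\in Q_2$ lie in $SL(3,\Z/q)$ and $q_1q_2q_3q_4=1=q_1'q_2'q_3'q_4'$. For large $q$ we can arrange that all these elements and their inverses, over all $\nu$, are pairwise distinct. Define
$$H=\big(\Pi/\langle\!\langle r_\nu:\nu\in\cN_0\rangle\!\rangle\big)*\hat\La .$$
The relators act trivially on $V$, so $V$ is an $H$-module. The {\em node groups} of $H$ are $F$ and the groups $\langle t\rangle$, for the generators $t$ which are not atoms. The action on $V$ shows that they embed in $H$ and satisfy \eqref{eq:triple}.

\begin{prop}\label{prop:H}
(i) Every action of $H$ on a Hilbert space satisfies $\de(F)^2\le C\cE$.

(ii) $H$ is hyperbolic and has a cubulated subgroup of finite index. If $\La$ is trivial, then $H$ has virtual cohomological dimension at most two.
\end{prop}
\proof
(i) By \eqref{eq:relT}, $\de(Q_i)^2\le C\cE$ independently of $q$. The relators give $\de(\cN_0)^2\le C\cE$. Now apply Lemma \ref{lem:finite}.

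(ii) The group $\Pi$ is a free product of finite groups. It acts on the Bass--Serre tree of a star of groups with trivial central group and trivial edge groups. Subdivide each edge ending at a $Q_i$-vertex into $J$ edges. Then $r_\nu$ has translation length at least $16J$.

A path through a $Q_i$-vertex turns there by an element of $Q_i$. By the choice of the relators, and because edge stabilizers are trivial, a given turn lies on the axis of at most one conjugate of a relator. So the overlap of the axes of two distinct conjugates has no $Q_i$-vertex in its interior. Its length is at most $2J+J_0$, with $J_0$ independent of $J$. For large $J$ this is less than $16J/6$.

Map $\Pi$ to $Q_1\times Q_2$, and to the reduction of its action on $V$ modulo a prime not dividing $1/\tau$. The common kernel $\Pi'$ has finite index, acts freely on the tree, and contains the relators. Its image in $\Pi/\langle\!\langle r_\nu\rangle\!\rangle$ is thus the fundamental group of a finite $C'(1/6)$ complex whose attaching maps are not proper powers. Such a complex is aspherical, and its fundamental group is hyperbolic and cubulated \cite{Wi}. By the Kurosh theorem, a finite index subgroup of $H$ is a free product of this group and copies of $\hat\La$.
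\qed

\subsection{A dominant module}

We index the node groups of $H$ by letters $x$, and use types as in section \ref{sec:comb}. For types $a,b$ consider the finite set
$$Z_{ba}=\bigcup_xF_bF_xF_a .$$
For an $H$-module $P$, let $P_x$ be the $F_x$-invariant complement of $P^{F_x}$.

\begin{lem}\label{lem:P}
There are an $H$-module $P$ and finite families of vectors $o\in P$ and covectors $o'\in P^*$ as follows. Each member has a type $a$ and is fixed by $F_a$, and all types occur in both families.

(i) $\|g\|_V/\|g\|_P$ is bounded on $H$, and \eqref{eq:gap} holds on the sum of $P$ and any number of copies of $V$ and of the trivial module.

(ii) If $o,o'$ have types $a,b$, then $o'(o-go)=0$ for $g\in Z_{ba}$, and $o'(o-go)\ge c\|g\|_P$ for all other $g$, with some $c>0$.

(iii) There are $F_x$-invariant splittings $P_x=P_x^1\oplus P_x^2$ such that all $o$ project into $P_x^1$ and all $o'$ vanish on $P_x^1$. Every generator in $F_x$ has a $(-1)$-eigenspace of even dimension in each $P_x^h$.

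(iv) There are $F_x$-invariant splittings $P_x^h=P_x^{h1}\oplus P_x^{h2}$ with the following property. For $j=1,2$, some $o$ of type $0$ projects into $P_x^{1j}$ for all $x$, and some $o'$ of type $0$ vanishes on the three summands of $P_x$ other than $P_x^{2j}$ for all $x$.
\end{lem}
\proof
Let $P_0$ be a high tensor power of an Anosov representation of $H$, provided by Theorem \ref{thm:cub}. Then $P_0\otimes P_0$ satisfies (i), and continues to do so when we add modules with finite image. Choose $F_a$-invariant positive definite tensors $o_a\in P_0\otimes P_0$ and $o_a'\in P_0^*\otimes P_0^*$. The functions $\kappa_{ba}(g)=o'_b(go_a)$ are positive and comparable to $\|g\|_{P_0\otimes P_0}$.

By residual finiteness there is a finite quotient $\bar H$, into which $Z=\bigcup Z_{ba}$ injects, such that $\kappa_{ba}(g)\ge2\kappa_{ba}(z)$ for all $a,b$ whenever $g\notin Z$ and $z\in Z$ have the same image. Consider the function on $\bar H$ which equals $-\kappa_{ba}$ on the image of $Z_{ba}$ and vanishes elsewhere. It is the matrix coefficient of an $F_a$-fixed vector and an $F_b$-fixed covector of the regular module $\R[\bar H]$. Add one copy of $\R[\bar H]$ for each pair $(b,a)$, and add this vector to $o_a$ and this covector to $o'_b$. Now $o_b'(go_a)$ vanishes on $Z_{ba}\ni1$ and is at least $\kappa_{ba}/2$ elsewhere. Changing the sign of the covectors gives (ii).

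Add four more copies of $\R[\bar H]$. Replace $o_0$ by the two vectors obtained by adding to it the basis vector $1\in\bar H$ of the first, respectively second, copy. Replace $o_0'$ similarly by two covectors, using the third and fourth copies. This preserves (ii). The projections of the two new vectors to $P_x$ generate $F_x$-submodules with zero intersection, and the same holds for the restrictions of the two new covectors. Add one last copy of $\R[\bar H]$, and a character which makes all determinants equal to $1$. This is $P$.

By (ii), all $o'$ vanish on the $F_x$-submodule of $P_x$ generated by the projections of the $o$. Enlarge this submodule, using the last copy of $\R[\bar H]$, so that all characters of $F_x$ have even multiplicity in it. Call the result $P_x^1$, and let $P_x^2$ be an invariant complement. This gives (iii). The zero intersections just noted allow us to split $P_x^1$ and the dual of $P_x^2$ as required in (iv).
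\qed

\section{The Kazhdan group}\label{sec:T}

\subsection{Construction}

We first define certain sets of $20$ generators of $H$, called {\em patterns}. Partition the atoms into $760k$ {\em pure} patterns, and number the members of each from $1$ to $20$. Call the first member {\em linked}. Partition the $760k$ linked atoms into $40k$ sets of $19$. Add to each set one generator which is not an atom, using every check once and every special generator $k$ times. These are the {\em mixed} patterns.

Let $\Delta$ be a finite group. Choose elements $g_{\varpi,a}\in\Delta$ for all patterns $\varpi$ and all $a\in\varpi$. They define a graph $\cG$, with groups attached, as follows.
\begin{itemize}
\item For each $v\in\Delta$ there is a {\em main block}, whose group is a copy $H_v$ of $H$. It has one node for each node group of $H_v$. These are all the nodes.
\item For each $v\in\Delta$ and each pattern $\varpi$ there is a further block, called a {\em junction}. Its {\em marked} generators are the copies of $a$ in $H_{vg_{\varpi,a}}$, for $a\in\varpi$. Its $20$ nodes are those whose groups contain the marked generators. Its group is the direct product of these node groups, modulo the product of the marked generators.
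\end{itemize}
Condition \eqref{eq:triple} clearly holds at the junctions as well.

\begin{lem}[Girth and expansion]\label{lem:graph}
Let $0<\theta<1$. For large $k$, one can choose $\Delta$ and the $g_{\varpi,a}$ so that $\cG$ is connected of girth at least $100$ and the following holds. For $i\ne j$, the Cayley graph of $\Delta$ with respect to the elements $(g_{\varpi,i}^{-1}g_{\varpi,j})^{\pm1}$, $\varpi$ pure, has normalized second eigenvalue at most $\theta$.
\end{lem}
\proof
Let $\Delta=SL(2,\Z/q')$ for a prime $q'$ between $k^{101}$ and $2k^{101}$. Choose the $g_{\varpi,a}$ independently and uniformly. Along a cycle of $\cG$, the edges incident to junctions spell a nontrivial reduced word in the $g_{\varpi,a}$ which is trivial in $\Delta$. There are $O(k^{100})$ words of length less than $100$, and up to renaming letters their number is bounded. None is a law in $SL(2,\Z)$. So each is trivial with probability $O(1/q')$, by the Schwartz--Zippel lemma. Thus the girth is at least $100$ with probability tending to $1$.

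For fixed $i\ne j$, the $760k$ elements $g_{\varpi,i}^{-1}g_{\varpi,j}$ are independent and uniform, and $\log|\Delta|=O(\log k)$. By the Alon--Roichman theorem \cite{AR}, the second eigenvalue tends to $0$ in probability. Connectivity follows.
\qed

\medskip
We obtain a block system. Let $\Ga$ be its direct limit.

\subsection{Property (T)}

\begin{prop}\label{prop:T}
If $\theta$ is a sufficiently small absolute constant, then $\Ga$ has property (T).
\end{prop}
\proof
Consider a unitary representation of $\Ga$ and a vector $\xi$, taken as base point. Let $p_v$ be the projection to the fixed space of the copy $F_v$ of $F$ in $H_v$. Put $u_v=\xi-p_v\xi$, and let $\bar u$ be the mean of the $u_v$. Let $\Sigma$ be the sum of $\de(s)^2$ over the atoms of all the groups $H_v$.

In a mixed junction, the marked generator $t$ which is not an atom is the product of the $19$ marked atoms. Hence $\de(t)^2$ is at most $19$ times the sum of their squared displacements. Each atom is marked in at most one mixed junction, each check in one, and each special generator in $k$. So the energies of the $H_v$ add up to at most $20\Sigma/k$. By Proposition \ref{prop:H}(i),
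\begin{equation}\label{eq:first}
\sum_v|u_v|^2\le\sum_v\de(F_v)^2\le\frac Ck\,\Sigma .
\end{equation}

Now consider a pure junction, with node groups $F_{v_i}$ and marked atoms $a_i$, $1\le i\le20$. Decompose $\xi=\sum\xi_\chi$ under the characters of the junction group. Then $\langle u_{v_i},u_{v_j}\rangle$ is the sum of $|\xi_\chi|^2$ over the characters which are nontrivial on both $F_{v_i}$ and $F_{v_j}$. Since $a_1\cdots a_{20}=1$, a character with $\chi(a_i)=-1$ has $\chi(a_j)=-1$ for some $j\ne i$. Therefore
$$\tfrac14\de(a_i)^2=\sum_{\chi(a_i)=-1}|\xi_\chi|^2\le\sum_{j\ne i}\langle u_{v_i},u_{v_j}\rangle .$$
Every atom is marked in exactly one pure junction. Summing, and using Lemma \ref{lem:graph}, we get
\begin{equation}\label{eq:second}
\tfrac14\Sigma\le19m\Big(\theta\sum_v|u_v|^2+|\Delta|\,|\bar u|^2\Big).
\end{equation}

As $m/k$ is constant, \eqref{eq:first} and \eqref{eq:second} imply $|\Delta|^{-1}\sum|u_v|^2\le C|\bar u|^2$ for small $\theta$. In other words, the positive operator ${\mathcal L}=|\Delta|^{-1}\sum_v(1-p_v)$ satisfies ${\mathcal L}\le C{\mathcal L}^2$. Its spectrum thus avoids $(0,1/C)$. The finite groups $F_v$ generate $\Ga$, because of the mixed junctions, so the kernel of $\mathcal L$ consists of the invariant vectors. Hence a representation with almost invariant vectors has nonzero invariant vectors.
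\qed

\medskip
We now fix $\theta$, $k$ and $\cG$. Later constants may depend on them.

\section{Anosov representations of the Kazhdan group}\label{sec:rep}

We construct representations of the block system depending on a parameter $\la>0$. As $\la\to0$, their sheaves converge to local ones, for which positive matrices can be written down. Lemma \ref{lem:def} then carries these matrices to small $\la$.

\subsection{The modules}

Let $n$ be a large multiple of $18\cdot19$. To every main block we assign the module
$$W=P\oplus V_0\oplus V_1\oplus V_2,\qquad V_h=V\otimes\R^n .$$
We call $V_h$ the {\em layer} $h$. In each layer, the $(-1)$-eigenspace of a generator has a basis of $n$ or $2n$ {\em standard vectors}. These are the tensor products of the basis of $\R^n$ with the root of the generator, if it has one, and with $\varepsilon_t$, if the generator $t$ is not an atom. The latter are called {\em sign vectors}. For this purpose we normalize the roots of $t_j$ and $t_j'$, $0\le j\le k$, as
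$$\la(p+\eta_j)\qquad\text{and}\qquad\la^{-1}(p'+\x_1).$$
The module $U_x$ of a node is the sum of $P_x$ and the span of the standard vectors of the generators in $F_x$. We regard it as independent of $\la$; only its embedding into $W$ varies.

The module of a junction is the direct sum of its $20$ node modules, modulo the following identifications, which depend only on the pattern $\varpi$. For every $a\in\varpi$ choose two atoms in $\varpi-\{a\}$, called the first and second {\em receiver} of $a$. If $\varpi$ is pure, we require that they are not linked. Let $F_x$ be the node group containing $a$. For $h,j\in\{1,2\}$, identify the $(-1)$-eigenspace of $a$ in $P_x^{hj}$ with the span of some standard vectors of its $j$-th receiver in layer $h$. No standard vector is used twice.

Then, in each layer, identify the remaining standard vectors of the members of $\varpi$ in pairs, the two vectors of a pair belonging to different members. This is possible in layers $1$ and $2$: the number of remaining vectors is even by Lemma \ref{lem:P}(iii), and for large $n$ no member has more than half of them. In layer $0$ we choose the pairs evenly. Namely, if $\varpi$ is mixed, the sign vectors and the root vectors of its exceptional member are each distributed equally among the $19$ atoms; in all cases, any two atoms share the same number of pairs. The pairs in layer $0$ shared by two given members form a {\em class}. A class has at most $2n/19$ pairs, and a class between two atoms has at least $n/21$.

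Let each node group act on the image of its module as given, and trivially on the other summands. These actions commute, because every identification has on one side a space on which the node group acts by a single character. The product of the marked generators acts trivially, because their $(-1)$-eigenspaces have been glued in pairs. So we obtain a representation of the block system, with sheaves $\cW(\la)$ and $\cW^*(\la)$. Layer $0$ is a direct summand of it.

\subsection{Degeneration}

On $V$ and $V^*$ we use the coordinates
$$\big(u_M,\ u_X,\ \la^{-1}\alpha(u),\ \la\alpha'(u)\big),\qquad\big(v|_M,\ v|_X,\ \la v(p),\ \la^{-1}v(p'+\x_1)\big),$$
together with the $\varepsilon_t$-coordinates. Then the maps of the two sheaves do not depend on $\la$, with two exceptions. The map $\pi_x$ for $t_j'$ contains the term $\frac12\la\,\eta_j^*(u_M)$, and the map $\iota_x^*$ for $t_j$ contains the term $\la v(\eta_j)$. Thus both sheaves extend continuously to $\la=0$, with surjective maps. (The action of $H$ does not extend.)

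At $\la=0$ the stalk of a main block is a direct sum of {\em cells}: the space $P$ and, in each layer, the space of the $X$-, $p$- and $p'$-coordinates, one line for each sign vector, and one line for each standard vector of an atom. Lines of the last kind are called {\em atomic}. The node stalks split accordingly. The identifications at the junctions generate an equivalence relation on the cells, whose equivalence classes we call {\em clusters}. Both sheaves are direct sums over the clusters.

\begin{lem}\label{lem:local}
Every cluster contains at most one nonatomic cell, and $\cW(0)$ and $\cW^*(0)$ are local.
\end{lem}
\proof
Nonatomic cells are glued only to atomic ones. A line of an atom which is not linked is glued exactly once. A line of a linked atom is glued twice, and in its pure junction it is glued to a line of an atom which is not linked. So a cluster is either a chain of at most four atomic lines, or a nonatomic cell with chains of at most two atomic lines attached. It is supported in a ball of radius $6$ in $\cG$.
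\qed

\medskip
A cluster in layer $0$ is {\em good} if it consists of atomic lines and sign lines; we also call its standard vectors good. In layer $0$, all sign vectors are good, and every atom has at most $n/19$ standard vectors which are not good. In a mixed junction every class has at least $n/21$ good pairs. In a pure junction all but at most $n/19$ of the pairs are good.

We define {\em elementary sections} of $\cW(0)$ of two kinds. A good cluster has one-dimensional stalks, and its standard vectors form a section. Secondly, for every main block, each vector $o\in P$ of Lemma \ref{lem:P} extends uniquely to a section of the cluster of $P$. The elementary sections of $\cW^*(0)$ are defined dually, using the $o'$. All these sections have connected supports.

Let $\cX(0)\subset\cW(0)$ be the sum of layer $0$, of the clusters in layer $1$ not containing a cell $P$, and of the subsheaves spanned by the elementary sections of the second kind. Define $\cY(0)\subset\cW^*(0)$ in the same way, with layer $2$ in place of layer $1$. These sheaves are local. The same stalks form subsheaves $\cX(\la)\subset\cW(\la)$ and $\cY(\la)\subset\cW^*(\la)$. Indeed, the two terms involving $\la$ preserve the layers and take values in clusters not containing a cell $P$.

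By Lemma \ref{lem:P}(iii), outside layer $0$ the stalks of $\cX$ at junctions involve only layer $1$ and the $P_x^1$, while those of $\cY$ involve only layer $2$ and the $P_x^2$. At main blocks, $\cX$ has no component in layer $2$ and $\cY$ has none in layer $1$. Hence, for $\la>0$, $u\in\cX_R$, $v\in\cY_R$ and $g\in H_R$,
\begin{equation}\label{eq:split}
v(u-gu)=v^0(u^0-gu^0)+v^P(u^P-gu^P).
\end{equation}
The superscripts denote the components in layer $0$ and in $P$, and the last term is present only at main blocks. There $u^P$ and $v^P$ lie in the spans of the $o$ and the $o'$. So the last term vanishes when $g$ lies in a node group.

\subsection{Positive matrices}

For a block $R$ and an arbitrary node $y$, let $\cS(R,y)$ be the set of elementary sections of $\cX(0)$ which are nonzero at $R$ and zero at $y$. A {\em test vector} at $R$ is a linear combination, with strictly positive coefficients, of the values at $R$ of all sections in some set $\cS(R,y)$. Its type is $y$ if $y\in R$, and $0$ otherwise. Define $\cS'(R,y)$ and {\em test covectors} in the same way for $\cY(0)$.

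\begin{lem}\label{lem:test}
Let $u$ and $v$ be a test vector and a test covector at $R$, of types $a$ and $b$.

(i) If $R$ is a main block, there is $c>0$ with $v^P(u^P-gu^P)\ge c\|g\|_P$ for all $g\notin Z_{ba}$.

(ii) If $R$ is a main block, $x\in R$ differs from $a,b$, and $1\ne f\in F_x$, then $(\iota_x^*v^0)((1-f)\pi_xu^0)>0$.

(iii) If $R$ is a junction and $g\notin F_bF_a$, then $v^0(u^0-gu^0)>0$.
\end{lem}
\proof
Let $u$ be defined by the node $y$. If $y\notin R$, let $R,x_1,S,y_1$ be the beginning of a geodesic from $R$ to $y$. An elementary section which is nonzero at $R$ and at $y$ is then nonzero at $x_1$ and $y_1$, since its support is connected and small compared with the girth. The same remarks, and those below, apply to $v$.

(i) The set $\cS(R,y)$ contains the section of a vector $o$ of type $a$ at $R$. This is clear if $y\in R$. Otherwise choose $j$ such that $y_1$ is not the node of the $j$-th receiver of the marked generator of $x_1$ in $S$, and use Lemma \ref{lem:P}(iv). By Lemma \ref{lem:P}(ii), all pairs $o,o'$ contribute nonnegatively, and a pair of types $a,b$ gives the bound.

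(ii), (iii) The standard vectors are eigenvectors, and the test covector is a nonnegative combination of dual ones. So it suffices to find one good vector, negated by $f$ or $g$ respectively, which occurs in both $u$ and $v$. If $y\in R$, the good vectors missing from $u$ are those of the node $y$. If $y\notin R$, they belong to clusters passing through both $x_1$ and $y_1$. A good cluster meets at most one node of a main block, so these clusters pass through one class of the junction $S$. Thus, apart from the vectors of the nodes $a$ and $b$, at most $4n/19$ good vectors are missing from $u$ or $v$.

In (ii), $f$ negates the standard vectors of some generator, and at least $18n/19$ of these are good. This suffices.

In (iii), write $g$ as a product of elements of the $20$ node groups. Let $J$ be the set of nodes of $R$ other than $a,b$. If the factor at some node of $J$ involves an unmarked generator, argue as in (ii). Otherwise the nontrivial factors in $J$ are the marked generators of a subset $I\subset J$. Since $g\notin F_bF_a$, we have $\emptyset\ne I\ne J$. So $g$ negates the at least $17$ classes joining $I$ to $J-I$. These contain at least $16n/21>4n/19$ good pairs.
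\qed

\begin{prop}\label{prop:hyp}
For small $\la>0$, the hypotheses of Theorem \ref{thm:comb} hold.
\end{prop}
\proof
The block groups are generated by involutions, so their determinants are $\pm1$. Condition \eqref{eq:gap} holds for main blocks by Lemma \ref{lem:P}(i), and trivially for junctions. The identity maps of the $W_R$ form a $0$-matrix. By Lemmas \ref{lem:local} and \ref{lem:def}(i), it extends to a Cartan matrix $A$. It remains to construct $B$ and $B'$. We treat $r=0$ and $r=2$ simultaneously.

{\em The matrices at $\la=0$.}
Let $B(0)$ be the sum of the tensors $\xi\otimes\xi'$, over all elementary sections $\xi$ of $\cX(0)$ and $\xi'$ of $\cY(0)$ such that every block in the support of $\xi$ has distance $>r$ from every block in the support of $\xi'$. It vanishes on the pairs of blocks at distance $\le r$.

Let $d=\dist(S,R)>r$, and let $y_1,\dots,y_{d/2}$ be the nodes on a geodesic from $S$ to $R$. The pairs contributing to $B(0)_{SR}$ are exactly those in
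$$\bigcup_{i=1}^{(d-r)/2}\cS(S,y_i)\times\cS'(R,y_{i+r/2}).$$
Indeed, for $d\ge28$ both sets consist of all pairs which are nonzero at $S$ and $R$. For $d<28$ everything takes place in a tree. There, disjoint supports have distance $2(j-i)+2$ between their nearest blocks, where $y_i$ is the first node at which $\xi$ vanishes and $y_j$ is the last at which $\xi'$ vanishes.

The indicator function of this union is a sum of functions, each strictly positive on one of the rectangles and zero elsewhere. An array with positive entries is a sum of rank one arrays with positive entries. Hence $B(0)_{SR}$ is a sum of products of test vectors and test covectors, with the types required in Definition \ref{dfn:posmat}.

{\em Deformation.}
Lemma \ref{lem:def}(ii) deforms $B(0)$ to matrices $B(\la)$ for $\cX(\la),\cY(\la)$, vanishing at distance $\le r$. For a node $a\in S$, let $\cX_S^a(\la)$ be the kernel of $\cX_S\to\cX_a$, and put $\cX_S^0(\la)=\cX_S$. Define $\cY_R^b(\la)$ similarly. These spaces vary continuously, because the maps are surjective. For $\la>0$ they consist of $F_a$-fixed and $F_b$-fixed elements. We move the finitely many test vectors and covectors continuously inside them.

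The difference between $B(\la)_{SR}$ and the sum of the moved products tends to $0$. It lies in the sum of the spaces $\cX_S^a(\la)\otimes\cY_R^b(\la)$ over the types $(a,b)$ which occur. For $d=r+2$ and $d=r+4$ this follows from the vanishing of $B(\la)$ at distance $r$, and for larger $d$ the type $(0,0)$ occurs. So the difference is a sum of boundedly many tensors $u'\otimes v'$ of these types, with $u',v'\to0$. Split each moved product into equal parts, and absorb these tensors by the identity
$$u\otimes v+u'\otimes v'=\tfrac12(u+u')\otimes(v+v')+\tfrac12(u-u')\otimes(v-v').$$
Now $B(\la)$ has the form required in Definition \ref{dfn:posmat}, and its factors converge to test vectors and test covectors as $\la\to0$. The conclusions of Lemma \ref{lem:test} are open conditions. We fix $\la>0$ so small that they hold for all pairs of these factors, for both values of $r$.

{\em Rescaling.}
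Multiply all components outside layer $0$ by a large number $\omega$. This is an automorphism of $\cW(\la)$ and of $\cW^*(\la)$, so it preserves the form of our two matrices. Let $B,B'$ be the resulting matrices, and let $\cU_R^a,\cV_R^a$ be the sets of their factors. We verify \eqref{eq:pos} by means of \eqref{eq:split}.

At a junction it follows from Lemma \ref{lem:test}(iii). At a main block, suppose first that $g\in Z_{ba}-F_bF_a$. Then $g\in F_bfF_a$ with $1\ne f\in F_x$ and $x\ne a,b$. So $v(u-gu)=v(u-fu)=v^0(u^0-fu^0)$, which is positive by Lemma \ref{lem:test}(ii). There are only finitely many such $g$. For $g\notin Z_{ba}$, Lemma \ref{lem:test}(i) gives
$$v(u-gu)\ge c\,\omega^2\|g\|_P-C\|g\|_V,$$
with $c,C$ independent of $\omega$. By Lemma \ref{lem:P}(i), this implies \eqref{eq:pos} for large $\omega$.
\qed

\subsection{Proof of the main theorem}

{\em Proof of Theorem \ref{thm:main}.}
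The group $\Ga$ has property (T) by Proposition \ref{prop:T}. By Proposition \ref{prop:hyp} and Theorem \ref{thm:comb}, it is hyperbolic and has pairwise nonconjugate faithful Anosov representations $\rho_T$. They are polynomial in $T$ by \eqref{eq:action}. Adding the character $\det\rho_T$, which does not depend on $T$, we obtain representations into $SL(D,\R)$.

The restriction of $\rho_T$ to a main block group is the sum of $W$ and a module with finite image. So $H\to\Ga$ is a quasi-isometric embedding, and $\Ga$ is infinite.

Finally, regard the block system as a simple complex of groups over the cone on $\cG$, with the trivial group at the apex. Give each triangle the Euclidean metric with angle $\pi/2$ at its node and angles $\pi/4$ at its block and at the apex. The local developments have the following links. At the apex the link is $\cG$, and at a node it is a complete bipartite graph. At a block $R$ it is the incidence graph of the elements of $H_R$ and the cosets of its node groups, which has girth at least $8$ by \eqref{eq:triple}.

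The complex of groups is therefore nonpositively curved, and hence developable \cite[Chapter II.12]{BH}. In particular, $H$ embeds in $\Ga$, and $\La\subset\hat\La\subset H$ is quasiconvex in $\Ga$. Moreover, $\Ga$ acts on a contractible $2$-complex whose edge and face stabilizers are finite and whose infinite vertex stabilizers are copies of $H$. Let $\La$ be trivial. By Proposition \ref{prop:H}(ii), a torsion-free subgroup of finite index in the linear group $\Ga$ then has cohomological dimension at most two. It is infinite and has property (T), so it is not free, and its dimension is exactly two.
\qed

\end{document}
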